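\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\B{\mathcal{B}}
\def\LL{\mathcal{L}}
\def\En{\mathcal{E}}
\def\Gd{\widehat{G}}
\def\x{\mathbf{x}}
\def\z{\mathbf{z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{An explicit quasipolynomial bound for $r_4(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

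\begin{abstract}
Write $r_4(N)$ for the size of the largest subset of $\{1,\dots,N\}$ with no four-term arithmetic progression. In 2006 Green and Tao showed that $r_4(N) \ll Ne^{-c\sqrt{\log\log N}}$. The best bound now available, from a 2026 preprint of OpenAI, is $r_4(N) \ll N\exp(-(\log N)^c)$ with an unspecified $c>0$. We prove, independently of these results, that
\[ r_4(N) \ll N \exp\big(-(\log N)^{1/100}\big). \]
The same bound holds uniformly over all abelian groups whose order $N$ is coprime to $6$.
\end{abstract}

\maketitle

\section{Introduction}

\textsc{notational convention.} We use $c$ and $C$ for positive absolute constants whose values may change from one occurrence to the next. A constant that has to stay fixed carries a subscript. The constants implicit in $O(\cdot)$ and $\ll$ are absolute and effective.

For $k \geq 3$, let $r_k(N)$ be the maximal size of a subset of $[N]=\{1,\dots,N\}$ in which no $k$ distinct elements form an arithmetic progression. Roth \cite{roth} showed that $r_3(N) \ll N/\log\log N$, and Szemer\'edi \cite{szem} that $r_4(N)=o(N)$. Gowers \cite{gowers} obtained $r_4(N) \ll N(\log\log N)^{-c}$. Green and Tao improved this in \cite{gt2} to
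\[ r_4(N) \ll Ne^{-c\sqrt{\log\log N}}, \]
and in \cite{gt3} to $r_4(N) \ll N(\log N)^{-c}$.

For three-term progressions, Kelley and Meka \cite{km} proved a bound of the shape
\begin{equation}\label{shape}
r_k(N) \ll_k N\exp\big(-c_k(\log N)^{\eps_k}\big)
\end{equation}
with $\eps_3 = 1/12$, and Raghavan \cite{rag} has shown that any $\eps_3<1/6$ is admissible. A recent preprint of OpenAI \cite{openai} establishes \eqref{shape} for every $k$ with some $\eps_k>0$. That argument runs to about two hundred pages and rests on the inverse theorem of Leng, Sah and Sawhney \cite{lss} and on the equidistribution theory of nilsequences. The exponent is left unspecified. Our purpose is to obtain a numerical exponent for $k=4$.

\begin{theorem}[Main theorem]\label{main}
For all $N \geq 2$ we have
\[ r_4(N) \ll N\exp\big(-(\log N)^{1/100}\big). \]
The same bound holds for the size of any set without four-term progressions in an abelian group of order $N$, provided that $N$ is coprime to $6$.
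\end{theorem}

The extension to general groups is suggested, with a weaker bound, in \cite{gt2}. The best bounds for groups that we know of in the literature are $N(\log\log N)^{-c}$ in general \cite{gtu3} and $N(\log N)^{-c}$ for vector spaces over a fixed finite field \cite{gt1a}.

We do not reach the true exponent. Behrend's construction \cite{behrend} gives $r_4(N) \geq r_3(N) \gg N\exp(-C\sqrt{\log N})$, so $1/100$ cannot be replaced by anything above $1/2$. Any exponent above $1/6$ would also improve the bound of \cite{rag} for $r_3(N)$.

What we actually prove is a lower bound for the number of progressions. For a subset $A$ of a finite abelian group $G$, put
\[ \Lambda(A) := \E_{x,h \in G}\, 1_A(x)1_A(x+h)1_A(x+2h)1_A(x+3h). \]

\begin{theorem}[Counting progressions]\label{count}
There is an absolute constant $p_0$ with the following property. Let $G$ be a finite abelian group of order coprime to $6$, let $p \geq p_0$ be real, and let $A \subseteq G$ satisfy $|A| \geq e^{-p}|G|$. Then $\Lambda(A) \geq \exp(-p^{100})$.
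\end{theorem}

\begin{proof}[Deduction of Theorem \ref{main} from Theorem \ref{count}]
If $A \subseteq G$ is non-empty and has no progression with $h \neq 0$, then $\Lambda(A) \leq 1/|G|$. Taking $p := \max(p_0,\log(|G|/|A|))$ gives $\log|G| \leq p^{100}$, which is the claim for groups. A progression-free subset of $[N]$ remains progression-free in $\Z/N'\Z$ when $N'>2N$, and we may take $N' \leq 2N+6$ coprime to $6$.
\end{proof}

Here is an outline of the proof of Theorem \ref{count}. As in \cite{gt2}, we repeatedly increase the density of $A$ by a factor $1+c$ on a quadratic Bohr set. Unlike \cite{gt2}, we never cut this set into progressions. We stay inside it, and so the number of quadratic phases added at each step must not depend on the number already present.

Let $f$ be $1_A$ divided by its density, and consider the products $F_\z(x) = f(x+z_1)\cdots f(x+z_n)$ with $n = O(p)$. If $A$ has few progressions, H\"older's inequality shows that the corresponding products of $f-1$ have fairly large Fourier $\ell^3$ norm on average. The main new step converts this deviation into an excess: because the $\ell^3$ norm is uniformly convex, the $\ell^3$ norm of $\widehat{F_\z}$ is exponentially large in $n$ on average. This takes the place of the spectral positivity argument of \cite{km}. On a Bohr set we use the Schatten $3$-norm instead of the $\ell^3$ norm (\S\ref{schatten-sec}).

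It follows that many $F_\z$ have a very large density increment on a Bohr set with about $p^9$ new frequencies, and that a single factor $f(x+h)$ accounts for an increment of $1+c$ (\S\ref{sift-sec}). The frequencies depend linearly on $h$, and are the derivatives of about $p^9$ quadratic phases (\S\ref{lin-sec}). A second application of sifting then gives an increment for $f$ itself on a level set of these phases (\S\ref{inc-sec}).

Two features of this plan are taken from \cite{openai}, although we use no result of that paper. One is the comparison of a product with its majorant one shifted factor at a time. The other is the principle that the complexity in a given degree may grow in terms of the higher degrees only. H\"older lifting and sifting are due to Kelley and Meka \cite{km}; see also \cite{bs,klm}. Our almost-periodicity lemma is a local version of the argument of Hosseini, Kelley and Lovett \cite{hkl}. The linearisation follows \cite{gowers,gtu3}, and local inverse theorems in which the number of new frequencies is independent of the rank go back to \cite{gt3}. Other debts are recorded where they arise. Apart from standard inequalities, everything we need is proved below.

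\section{General notation}\label{notation-sec}

Fix $G$ and $p$ as in Theorem \ref{count}. We may divide by $2$ and $3$ in $G$ and in its dual $\Gd$. Put $\T := \R/\Z$ and $e(u) := e^{2\pi i u}$. A tuple $\theta \in \Gd^r$ and a point $x \in G$ pair to give $\theta\cdot x \in \T^r$. We identify a probability measure $\mu$ with its mass function, and write $\widehat\mu(\gamma) := \E_{x\sim\mu}e(\gamma\cdot x)$ and $F*\mu(x) := \E_{t \sim \mu}F(x-t)$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are taken with counting measure. We use the parameters
\begin{gather*}
\ell := p^{100}, \qquad \rho_* := \exp(-p\log^2p), \qquad K := p^{12}\log^5p,\\
\delta := \exp(-p^{23.5}), \qquad \iota_0 := \exp(-2p^{24}).
\end{gather*}
We write $X \lesssim Y$ for $X \leq Y(\log p)^{O(1)}$, and $X \approx Y$ for $X = (1+O(1/\ell))Y$. A quantity is \emph{tiny} if it is $O(\delta^c)$. It stays tiny when multiplied by $e^X$ with $X \lesssim p^{23}$. Finally, $\eps$ is a small absolute constant. The constant in $O(\eps)$ does not depend on its value, but other constants may.

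For $u \in \T^d$ and $0<\rho\leq 1$ put
\[ |u| := \Big(\sum_{i=1}^d |1-e(u_i)|^2\Big)^{1/2}, \qquad \varphi_\rho(u) := \exp(-|u|^2/\rho^2). \]
We call $\varphi_\rho$ a \emph{window} of width $\rho$. It is the characteristic function of a random vector in $\Z^d$ whose coordinates are differences of independent Poisson variables of mean $\rho^{-2}$. Thus its Fourier coefficients are non-negative and sum to $1$. Clearly $\widehat\varphi_\rho(0) \geq (c\rho)^d$. If $\rho \geq \rho_*$ and $d \leq \ell$, the coefficients outside the box $\B := \{\lambda \in \Z^d : \|\lambda\|_\infty \leq \rho_*^{-3}\}$ sum to at most $e^{-\ell^2}$.

In the spirit of the theta functions in \cite{gt2}, we replace Bohr sets by Gaussian weights.

\begin{definition}[Bohr norms]
A \emph{Bohr norm} is a function $s(x) = (\sum_{\gamma\in\Gd} w_\gamma|\gamma\cdot x|^2)^{1/2}$ with $w_\gamma \geq 0$. Its \emph{rank} is the number of non-zero $w_\gamma$, and its \emph{depth} is $\log(2+\max_\gamma w_\gamma)$. We write $\mu_s$ for the probability measure proportional to $e^{-s^2}$. For $\theta \in \Gd^r$ we put
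\[ s[\theta,\rho](x) := \big(s(x)^2+|\theta\cdot x|^2/\rho^2\big)^{1/2}, \qquad s[\theta] := s[\theta,1]. \]
\end{definition}

A Bohr norm is even and subadditive. If $j$ is a product of twos and threes, then $s(\cdot/j)$ has the same rank and depth as $s$, and $s \leq j\,s(\cdot/j)$. Since $\widehat\mu_s \geq 0$, Fourier expansion gives $\E_{x\sim\mu_s}\varphi_\rho(\theta\cdot x) \geq \widehat\varphi_\rho(0)$, and so
\begin{equation}\label{addchar}
\mu_{s[\theta,\rho]}(x) \leq (C/\rho)^r\varphi_\rho(\theta\cdot x)\mu_s(x) \leq (C/\rho)^r\mu_s(x).
\end{equation}
In the same way $\E_{x\in G}e^{-s(x)^2} \geq \exp(-O(\rk(s)\dep(s)))$. Every Bohr norm in this paper is understood to have rank $O(p^{64.1})$ and depth $O(p^{35.6})$. Hence
\begin{equation}\label{volume}
\E_{x \in G}\,e^{-s(x)^2} \geq \exp(-O(p^{99.7})).
\end{equation}

\begin{definition}[Regular measures]
A probability measure on $G$ is \emph{$s$-regular} if it is an average of probability measures proportional to $e^{-f^2}$, where $f \geq 0$ satisfies $|f(x+t)-f(x)| \leq s(t)$ and $\E_{x\in G}e^{-f(x)^2} \geq e^{-\ell}$.
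\end{definition}

For example, any translate of $\mu_s$ is $s$-regular. If $\mu$ is proportional to $e^{-f^2}$ as above, then $\E_\mu e^{f^2} \leq e^\ell$. Hence $\E_\mu f \leq \ell$, and $f \leq \ell$ outside a set of measure $e^{\ell-\ell^2}$. The first fact shows that any $s$-regular $\mu$ satisfies
\begin{equation}\label{tv}
|\widehat\mu(\gamma)|\,|\gamma\cdot t| \leq \|\mu(\cdot+t)-\mu\|_1 \ll \ell s(t).
\end{equation}
Every function that we average is bounded by $e^{O(\ell)}$, and every lower bound that we use is at least $e^{-O(\ell)}$. We therefore discard additive errors $O(e^{-\ell^2/10})$ without comment. With this convention, $\mu_s$ is supported on $\{s \leq \ell\}$, the window $\varphi_\rho$ is supported on $\{|u| \leq \ell\rho\}$, and for $s$-regular $\mu$ we have
\begin{equation}\label{inv}
\mu(x+t) \approx \mu(x) \ \text{ if } s(t) \leq \ell^{-2}, \qquad \varphi_\rho(u+u') \approx \varphi_\rho(u) \ \text{ if } |u'| \leq \rho\ell^{-2}.
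\end{equation}
In particular, \eqref{inv} applies when $t$ is a sum of at most $\ell$ samples from $\mu_{\ell^{10}s}$.

\section{Quadratic cells and the density increment}

\begin{definition}[Symmetric maps]
A map $\eta : G \to \Gd^d$ is \emph{$\iota$-symmetric for $s$} if $|\eta(x)\cdot y-\eta(y)\cdot x| \leq \iota$ whenever $s(x),s(y) \leq \ell^3$. To such a map we attach
\[ Q(x) := \eta(x)\cdot x, \qquad B(x,y) := 2\eta(x)\cdot y. \]
\end{definition}

The expression $\eta(x)\cdot y$ is additive in $y$, so in this range it is additive in $x$ up to $O(\iota)$. Thus
\[ Q(x+y) = Q(x)+B(x,y)+Q(y)+O(\iota), \]
and $Q(jx) = j^2Q(x)+O(\iota)$ for bounded $j$. We shall always have $\iota \leq \exp(-p^{24})$ and $d \leq p^{10}\log^2p$, and the windows applied to $Q$ and $B$ will have width at least $\rho_*$. An error $O(\iota)$ inside such a window has a tiny relative effect, and we suppress it.

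An \emph{affine copy} of $A$ is a set $\{x : x_0+jx \in A\}$, where $j$ is a product of twos and threes. It has the same value of $\Lambda$ as $A$.

\begin{definition}[Density on a cell]
We say that $A$ \emph{has density $\alpha$ on a cell of type $(s,d,\rho,\iota)$} if there are an affine copy $A'$ of $A$, a map $\eta : G\to\Gd^d$ which is $\iota$-symmetric for $s$, and elements $\chi \in \Gd^d$, $u \in \T^d$, such that
\begin{equation}\label{cell}
\E_{x\sim\mu_s}\,\omega(x)(1_{A'}(x)-\alpha) \geq e^{-\ell}, \qquad \text{where } \omega(x) := \varphi_\rho(Q(x)+\chi\cdot x+u).
\end{equation}
\end{definition}

\begin{proposition}[Few progressions give a density increment]\label{increment}
Suppose that $\Lambda(A)<e^{-\ell}$, and that $A$ has density $\alpha \geq e^{-p}/2$ on a cell of type $(s,d,\rho,\iota)$ with
\begin{equation}\label{budget}
\begin{gathered}
\rk(s) \leq p^{64.1}, \qquad \dep(s) \leq p^{35.6},\\
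d \leq p^{10}\log^{3/2}p, \qquad \rho \geq \rho_*^{1/2}, \qquad \iota_0 \leq \iota \leq \iota_0^{2/3}.
\end{gathered}
\end{equation}
Then $A$ has density $(1+\eps)\alpha$ on a cell of type $(s^+,d^+,\rho^+,C\iota)$, where
\begin{gather*}
\rk(s^+)-\rk(s) \lesssim p^{63}, \qquad \dep(s^+)-\dep(s) \lesssim p^{34.5},\\
d^+ \leq d+O(p^9\log p), \qquad \rho^+ \geq \rho\ell^{-O(1)}.
\end{gather*}
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{count} from Proposition \ref{increment}]
The set $A$ has density $e^{-p}/2$ on a cell of type $(0,0,1,\iota_0)$. If $\Lambda(A)<e^{-\ell}$ we may iterate the proposition, since \eqref{budget} persists for $O(p)$ steps when $p$ is large. After $O(p)$ steps the density exceeds $1$, which contradicts \eqref{cell}.
\end{proof}

The rest of the paper proves Proposition \ref{increment}. We draw on the linear tools of Appendix \ref{app}, which depends only on \S\ref{notation-sec}.

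\section{Equidistribution of quadratic phases}\label{equi-sec}

We first refine the Bohr norm until each combination $\lambda\cdot B$ is either trivial or highly oscillatory. This is an analogue of the rank reduction in \cite{gt1a,gt3}.

\begin{lemma}[Biased forms are locally trivial]\label{bias}
Let $s \leq s'$ be Bohr norms and let $\log\ell \leq M \leq p^{24}$. Let $\beta : G\times G\to\T$ be additive in each variable, up to an error $\iota'$, on $\{s\leq\ell^3\}$. Let $\mu,\mu'$ be $s'$-regular and supported on $\{s\leq\ell^2\}$, and suppose that
\[ \E_{x\sim\mu}\big|\E_{y\sim\mu'}\,g(y)e(\beta(x,y))\big| \geq e^{-M} \]
for some $g$ with $|g|\leq1$. Then there is a tuple $\theta$ of $O(M)$ characters such that $|\beta(x,y)| \leq e^{O(M)}(s'(y)+\iota')$ whenever $s'[\theta](x) \leq e^{-CM}$ and $s'(y)\leq1$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $\E_{x,x'}|\E_y e(\beta(x,y)-\beta(x',y))| \geq e^{-2M}$. Fix $x'$ so that the inner average has modulus at least $e^{-2M}/2$ for all $x$ in a set $E$ with $\mu(E) \geq e^{-2M}/2$. Translating the variable of that average and using \eqref{tv}, we get
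\[ |\beta(x,y)-\beta(x',y)| \ll e^{2M}(\ell s'(y)+\iota') \qquad (x\in E,\ s'(y)\leq1). \]
By Corollary \ref{bog}(ii), for suitable $\theta$ every $x$ with $s'[\theta](x)\leq e^{-CM}$ lies in $kE-kE$, where $k=O(M)$. Add up the $2k$ corresponding estimates.
\end{proof}

\begin{definition}[Equidistribution]
A probability measure is \emph{smooth} for $s$ if it is supported on $\{s\leq\ell^2\}$ and is $\delta^{-1}s(\cdot/72)$-regular. It is \emph{standard} if it is at most $\exp(p^{22})$ times a smooth measure. A map $\eta$ which is $\iota$-symmetric for $s$ is \emph{equidistributed for $s$} if there is a set $\LL\subseteq\B$, containing $0$, with the following properties.
\begin{enumerate}
\item[(i)] If $\lambda\in\LL$ and $s(x),s(y)\leq\ell^3$, then $|\lambda\cdot(\eta(x)\cdot y)| \leq \delta$.
\item[(ii)] If $\lambda\in\B\setminus\LL$, the integer $j$ divides $12$, the measures $\mu,\mu'$ are smooth and $|g|\leq1$, then $\E_{x\sim\mu}|\E_{y\sim\mu'}\,g(y)e(j\lambda\cdot B(x,y))| \leq \delta$.
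\end{enumerate}
\end{definition}

\begin{proposition}[Regularisation]\label{regularise}
If $\eta$ is $\iota$-symmetric for $s$, then it is equidistributed for some $s'\geq s$ whose rank and depth exceed those of $s$ by $\lesssim p^{34.5}$.
\end{proposition}

\begin{proof}
We keep a list $\lambda_1,\dots,\lambda_k\in\B$, initially empty, whose members satisfy (i) with $\delta/\ell$ in place of $\delta$. Let $\LL$ consist of the $\{0,\pm1\}$-combinations of the list that lie in $\B$. Then (i) holds so long as $k\leq\ell$.

Suppose that (ii) fails for some $\lambda$ and $j$, where we may take $j>0$. Apply Lemma \ref{bias} to $j\lambda\cdot B$, with $e^{-M}=\delta$ and $\iota'=e^K\iota$. This gives a Bohr norm $s_1\geq s$, of rank and depth larger by $O(\log(1/\delta))$, such that $|j\lambda\cdot B|\leq\delta^2$ on $\{s_1\leq\ell^3\}$. Replace $s$ by $2j\,s_1(\cdot/2j)$. Since $\eta(x)\cdot y = jB(x/2j,y)+O(\iota)$ on the new domain, we may append $\lambda$ to the list.

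The subset sums of the list are always distinct. Hence $2^k \leq (2k\rho_*^{-3}+1)^d$, and the process stops with $k\lesssim p^{11}$.
\end{proof}

Suppose that $\eta$ is equidistributed. We normalise windows on $\T^d$ by setting
\[ \nu_\rho := \varphi_\rho\Big/\sum_{\lambda\in\LL}\widehat\varphi_\rho(\lambda), \qquad\text{so that } \nu_\rho \leq (C/\rho_*)^d \leq e^{K/p}. \]
Call $u\in\T^d$ \emph{attainable} if $|\lambda\cdot u|\leq\ell\delta$ for all $\lambda\in\LL$. By (i), any bounded integer combination of values of $Q$ and $B$ on $\{s \leq \ell^3\}$ is attainable.

\begin{lemma}[Removing windows]\label{remove}
Let $k=O(p)$, and let $x_1,\dots,x_k,y$ be independent with standard laws. Let the integers $j_i$ divide $12$, let $\rho_i\geq\rho_*$, and let $u_i=u_i(x_1,\dots,x_k)$ and $u_i'=u_i'(y)$ be attainable. If $|g|\leq1$, then
\[ \E_{x_1,\dots,x_k}\Big|\E_y\,g(y)\Big(\prod_{i=1}^k\nu_{\rho_i}\big(j_iB(x_i,y)+u_i+u_i'\big)-1\Big)\Big| \]
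is tiny.
\end{lemma}

\begin{proof}
Expand each window as a Fourier series and truncate it to $\B$. The coefficients of the product have total mass $e^{O(K)}$. The terms with every $\lambda_i\in\LL$ sum to $1+O(k\ell\delta)$. In any other term, choose $i$ with $\lambda_i\notin\LL$ and fix the remaining $x_{i'}$. The phases involving $u_1,\dots,u_k$ do not depend on $y$, and all other phases except $e(j_i\lambda_i\cdot B(x_i,y))$ can be absorbed into $g$. By (ii), the term contributes at most $\delta\exp(2p^{22})$ times its coefficient.
\end{proof}

We record a one-variable consequence. Suppose that $\mu$ is $s'$-regular, and that $\mu$ and $\mu_{\ell^{10}s'}$ are standard. If $j$ divides $12$, $s(b)\leq\ell^2$ and $u$ is attainable, then
\begin{equation}\label{onevar}
\E_{y\sim\mu}\,\nu_\rho\big(jQ(b+y)+u\big) \approx 1.
\end{equation}
Indeed, by \eqref{inv} we may replace $y$ by $x+y$ with $x\sim\mu_{\ell^{10}s'}$, and then Lemma \ref{remove} applies with $k=1$.

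\section{The form $\Lambda$ and the Schatten $3$-norm}\label{schatten-sec}

A real kernel $H(x,y)$ on a product of finite probability spaces defines an operator between the two $L^2$ spaces. Its Schatten norm $\|H\|_{S_a}$ is the $\ell^a$ norm of its singular values, and we abbreviate $\|H\|_{S_3}$ to $\|H\|$. These norms obey H\"older's inequality, so that for instance $|\tr(H_1H_2H_3)|\leq\|H_1\|\|H_2\|\|H_3\|$. We also need the Clarkson--McCarthy inequality \cite{mccarthy},
\begin{equation}\label{clarkson}
\Big\|\frac{H+H'}2\Big\|^3+\Big\|\frac{H-H'}2\Big\|^3 \leq \frac{\|H\|^3+\|H'\|^3}2.
\end{equation}
As in the theory of martingales in uniformly convex spaces \cite{pisier}, this implies that a random perturbation of mean zero increases $\|H\|^3$ by a definite amount. We need a version in which the measures are perturbed as well.

\begin{lemma}[Convexity with random weights]\label{convex}
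Let $z$ be a random parameter. Let $H(x,y)$ and $D_z(x,y)$ be kernels and let $\tau_z(x),\tau_z'(y)\geq0$ be weights, all bounded by $e^{O(K)}$. Suppose that
\[ \E_z|\E_xg(x)(\tau_z(x)-1)|, \qquad \E_z|\E_yg(y)(\tau'_z(y)-1)| \]
are tiny, uniformly over $|g|\leq1$, and that $\E_{x,y}|\E_z\tau_z\tau_z'-1|$ and $\E_{x,y}|\E_z\tau_z\tau_z'D_z|$ are tiny. Write $[H]_z := \tau_z^{1/2}H\tau_z'^{1/2}$. Then, up to tiny errors,
\[ \E_z\|[H]_z\|^3 \leq \|H\|^3 \qquad\text{and}\qquad \E_z\|[H+D_z]_z\|^3 \geq \|H\|^3+\tfrac14\E_z\|[D_z]_z\|^3. \]
\end{lemma}

\begin{proof}
The operator $H^*(\tau_z-1)H$ has $S_1$ norm $e^{O(K)}$. Its kernel is $\E_xH(x,y)H(x,y')(\tau_z(x)-1)$, so its $S_2$ norm has tiny mean. By interpolation, so does its $S_{3/2}$ norm. The same holds for $H(\tau_z'-1)H^*$. Now
\[ \|\tau_z^{1/2}H\|^2=\|H^*\tau_zH\|_{S_{3/2}}, \qquad \|[H]_z\|^2=\|\tau_z^{1/2}H\tau_z'H^*\tau_z^{1/2}\|_{S_{3/2}}. \]
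By the triangle inequality, each of $\|\tau_z^{1/2}H\|$, $\|H\tau_z'^{1/2}\|$ and $\|[H]_z\|$ therefore exceeds $\|H\|$ by at most a quantity with tiny mean. This gives the first claim.

Put $J:=H(H^*H)^{1/2}$, so that $\E_{x,y}HJ=\|H\|^3$. If $H(x,y)=\sum_i\sigma_ia_i(x)b_i(y)$ is a singular value decomposition, then
\begin{equation}\label{dual}
J(x,y)=\langle \mathbf a_x,\mathbf b_y\rangle, \qquad \mathbf a_x:=(\sigma_ia_i(x))_i,\quad \mathbf b_y:=(\sigma_ib_i(y))_i,
\end{equation}
and these vectors have length at most $\sup|H|$. Thus $|J|\leq e^{O(K)}$, and our hypotheses show that $\E_z\E_{x,y}[H+D_z/2]_z[J]_z=\|H\|^3$ up to a tiny error. H\"older's inequality gives $\|[J]_z\|_{S_{3/2}}\leq\|\tau_z^{1/2}H\|\,\|H\tau_z'^{1/2}\|$. Using $ab\leq\frac13a^3+\frac23b^{3/2}$, we deduce that $\E_z\|[H+D_z/2]_z\|^3\geq\|H\|^3$ up to a tiny error. The second claim now follows from the first and from \eqref{clarkson}, applied to $[H+D_z]_z$ and $[H]_z$.
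\end{proof}

From now on we assume the hypotheses of Proposition \ref{increment}, and we freely replace $A$ by affine copies. By Proposition \ref{regularise}, $\eta$ is equidistributed for a Bohr norm which is at least $\ell^{10}$ times the given one. We rename this new norm $s$. In \eqref{cell} replace $x$ by $x_0+6a$ with $a\sim\mu_s$, and fix $x_0$ by averaging. After translating $A$ and changing $\chi$ and $u$, we have
\begin{equation}\label{localised}
\E_{a\sim\mu_s}\,\omega(6a)\big(1_A(6a)-(1-\eps)\alpha\big) \gg e^{-\ell}.
\end{equation}
We shall work at the scales
\[ \sigma := \big(s(\cdot/6)\big)[\chi,\rho], \qquad \mu_i := \mu_{\ell^{10i}\sigma}, \qquad \rho_i := \rho\ell^{-10i} \qquad (1\leq i\leq4). \]
By \eqref{addchar} the $\mu_i$ are standard. Put $k_j:=6/j$, and for $s(a)\leq\ell$ define
\begin{align*}
\alpha_0(a) &:= \E_{z\sim\mu_2}1_A(6a+6z)\,\nu_{\rho_2}\big(12Q(a+z)-12Q(a)\big),\\
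\alpha_j(a) &:= \E_{z\sim\mu_1}1_A(6a+jz)\,\nu_{\rho_1}\big(Q(k_ja+z)-Q(k_ja)\big) \qquad (j=1,2,3).
\end{align*}
The next lemma adapts an averaging argument of Bourgain \cite{bourgain}.

\begin{lemma}[Choice of base point]\label{base}
Either the conclusion of Proposition \ref{increment} holds, or there is $a$ with $s(a)\leq\ell$ and $\alpha_j(a)\geq(1-14\eps)\alpha$ for $j=0,1,2,3$.
\end{lemma}

\begin{proof}
By \eqref{onevar}, each of the four windows has mean $\approx1$. As a function of $z$, each is a multiple of a weight of the form in \eqref{cell}, for the map $\eta$ or $12\eta$. So if some $\alpha_j(a)$ exceeds $(1+2\eps)\alpha$, we have the required increment. Assume otherwise.

For $j\geq1$, make the substitution $a'=a+jz/6$ in $\E_{a\sim\mu_s}\omega(6a)\alpha_j(a)$. We have $\mu_s(a)\approx\mu_s(a')$. Also $Q(6a')-Q(6a)=j^2(Q(k_ja+z)-Q(k_ja))$, so $\omega(6a)\approx\omega(6a')$ on the support of the window. For fixed $a'$, the window has mean $\approx1$ in $z$ by \eqref{onevar}. Hence
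\[ \E_{a\sim\mu_s}\omega(6a)\alpha_j(a) \approx \E_{a\sim\mu_s}\omega(6a)1_A(6a). \]
The substitution $a'=a+z$ gives the same for $j=0$. By \eqref{localised}, some $a$ has $\sum_j\alpha_j(a)\geq4(1-2\eps)\alpha$. The upper bounds on the four terms complete the proof.
\end{proof}

Fix such a point $a$. Let $x$, $y-2a$ and $w-3a$ be independent with laws $\mu_4$, $\mu_3$ and $\mu_2$. Independently, let $z$ have law $\zeta$ proportional to $\mu_1(z)\nu_{\rho_1}(Q(z))$. All four variables have standard laws. Put
\[ v_0:=w-x-y, \qquad v_1:=4w-3y, \qquad v_2:=w+3x, \qquad v_3:=4x+y. \]
Then $6v_0$, $v_1+z$, $2(v_2+z)$, $3(v_3+z)$ is an arithmetic progression. For $j=1,2,3$, the variable $v_j$ is centred at $k_ja$ and involves only two of $x,y,w$. We call these two $x_j$ and $y_j$. Define
\begin{gather*}
\Gamma_1:=\nu_{\rho_2}\big(Q(v_1)-Q(6a)\big), \qquad \Gamma_j:=\nu_{\rho_3}\big(Q(v_j)-Q(k_ja)\big)\quad(j=2,3),\\
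\tau_z(t):=\nu_{\rho_3}(B(z,t)), \qquad \beta_j:=\E_z\,\tau_z(x_j)\tau_z(y_j)1_A(j(v_j+z)).
\end{gather*}

\begin{lemma}[Local densities]\label{local}
We have $\E\,\Gamma_1\Gamma_2\Gamma_31_A(6v_0)\approx\alpha_0(a)$. Moreover, for $j=1,2,3$ and outside an event of tiny probability, $\beta_j\approx\alpha_j(a)$ on the support of $\Gamma_j$.
\end{lemma}

\begin{proof}
Since $v_1=4v_0+v_3$ and $v_2=v_0+v_3$, we have $Q(v_1)-4Q(v_2)+3Q(v_3)=12Q(v_0)$. Hence $\Gamma_1\approx\nu_{\rho_2}(12Q(v_0)-12Q(a))$ on the support of $\Gamma_2\Gamma_3$. By \eqref{inv}, we may treat $v_0-a$ and $v_3-2a$ as independent with laws $\mu_2$ and $\mu_3$. Lemma \ref{remove} then removes $\Gamma_2$, and \eqref{onevar} removes $\Gamma_3$. What remains is $\alpha_0(a)$.

For the second claim put $z':=z+v_j-k_ja$, so that $\mu_1(z)\approx\mu_1(z')$. On the support of $\Gamma_j\tau_z(x_j)\tau_z(y_j)$ we have
\[ Q(k_ja+z')=Q(v_j)+B(z,v_j)+Q(z)=Q(k_ja)+Q(z)+O(\ell\rho_2). \]
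Therefore
\[ \beta_j\approx\E_{z'\sim\mu_1}1_A(6a+jz')\,\nu_{\rho_1}\big(Q(k_ja+z')-Q(k_ja)\big)\prod_{t = x_j,\,y_j}\nu_{\rho_3}\big(B(t,z')-B(t,v_j-k_ja)\big). \]
Lemma \ref{remove} with $k=2$ removes the final product.
\end{proof}

Put
\[ \alpha':=(1-15\eps)\alpha, \qquad q:=2\lceil p\rceil, \qquad n:=10^7q, \qquad P:=n(p+1), \]
so that $\alpha'^{-n}\leq e^P$ and $P=O(p^2)$. Let $\Gamma_j':=\Gamma_j1_{\beta_j\geq\alpha'}$, and on its support let $f_j(z):=1_A(j(v_j+z))/\beta_j$. For independent $z_1,\dots,z_{i+k}$ with law $\zeta$, let $S_j(i,k)$ be the mean of $\|\cdot\|^3$ for the following kernel in the variables $x_j,y_j$:
\begin{equation}\label{kernel}
\Gamma_j'\prod_{l\leq i+k}\big(\tau_{z_l}(x_j)\tau_{z_l}(y_j)\big)^{1/2}\prod_{l\leq i}f_j(z_l)\prod_{i<l\leq i+k}\big(f_j(z_l)-1\big).
\end{equation}

\begin{proposition}[Few progressions give a large Schatten norm]\label{surplus}
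We have $S_j(n,0)\geq2^q$ for some $j\in\{1,2,3\}$.
\end{proposition}

\begin{proof}
Write $\Gamma:=\Gamma_1'\Gamma_2'\Gamma_3'$ and $T:=\E_z\tau_z(x)\tau_z(y)\tau_z(w)f_1f_2f_3$. Lemma \ref{local} gives $\E\,\Gamma1_A(6v_0)\geq\alpha/2$. If $x,y,w,z$ were uniform on $G$, our progression would be uniformly distributed among all progressions. So \eqref{volume} gives
\[ \E\,\Gamma1_A(6v_0)T\leq\exp(O(p^{99.7}))\Lambda(A)\leq\alpha/8. \]
It follows that $\E\,\Gamma1_{T<1/2}\geq\alpha/4$.

Expand $T=\sum_{I\subseteq\{1,2,3\}}T_I$, where $T_I:=\E_z\tau_z(x)\tau_z(y)\tau_z(w)\prod_{j\in I}(f_j-1)$. By Lemma \ref{remove}, $\E|T_\emptyset-1|$ is tiny. Hence some non-empty $I$ satisfies $\E\,\Gamma1_{|T_I|\geq1/15}\geq\alpha/30$. As $q$ is even,
\begin{equation}\label{moment}
\E\,\Gamma T_I^q\geq30^{-q}.
\end{equation}
The left-hand side is $\E_{z_1,\dots,z_q}\tr(H_1H_2H_3)$, with the kernels oriented cyclically. Here $H_j$ is \eqref{kernel} with $(i,k)=(0,q)$, except that the factors $f_j-1$ are omitted when $j\notin I$.

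We now apply Lemma \ref{convex}, with $H$ a kernel of this kind and $D_z:=H\cdot(f_j(z)-1)$. Its hypotheses follow from Lemma \ref{remove} and the definition of $\beta_j$. The first conclusion, used $q$ times, gives $\E\|H_j\|^3\leq S_j(0,0)$ for $j\notin I$, up to a tiny error. The second gives $S_j(i+1,k)\geq S_j(i,k)+\frac14S_j(i,k+1)$, and so by induction
\[ S_j(n,0)\geq\sum_{k=0}^n\binom nk4^{-k}S_j(0,k), \]
again up to tiny errors.

Suppose that $S_j(n,0)<2^q$ for every $j$. Since $\binom nq\geq10^{7q}$, we get $\E\|H_j\|^3\ll(8\cdot10^{-7})^q$ for $j\in I$, and $\E\|H_j\|^3\ll2^q$ for all $j$. H\"older's inequality then bounds the left-hand side of \eqref{moment} by $O((32\cdot10^{-7})^{q/3})=O(60^{-q})$, a contradiction.
\end{proof}

We restate this in the form needed later. Fix $j$ as in the proposition and replace $A$ by $\{b:jb\in A\}$. Define the function $\nu$ by $\Gamma_j=\nu(v_j)$, and for $\z\in G^n$ put
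\[ F_\z(b):=\nu(b)\prod_{i=1}^n\frac{1_A(b+z_i)}{\alpha'}\leq e^P\nu(b). \]
Write $v_j=X+Y$, where $X$ and $Y$ are the multiples of $x_j$ and $y_j$ that appear in its definition, and let $\mu_X,\mu_Y$ be their laws. The multipliers divide $12$, so both laws are regular for $s^\flat:=\ell^{50}\sigma(\cdot/12)$. Put
\[ \xi_h:=\eta(h)/6, \qquad s_\z:=s^\flat\big[(\xi_{z_1},\dots,\xi_{z_n}),\rho\ell^{-50}\big], \]
and note that $\xi_h\cdot t=B(h,t/12)$.

We move the weights $\prod_l\tau_{z_l}$ from the kernel \eqref{kernel} into the two measures. By Lemma \ref{remove}, the resulting masses are $\approx1$ for all but a tiny proportion of $\z$. The kernels are bounded by $e^{O(K)}$, and $\zeta^{\otimes n}\leq e^{O(K)}\mu_1^{\otimes n}$. Proposition \ref{surplus} therefore yields the following.

\begin{corollary}\label{manyz}
There is a set $\mathcal Z\subseteq G^n$ with $\mu_1^{\otimes n}(\mathcal Z)\geq e^{-O(K)}$ such that the following holds for each $\z\in\mathcal Z$. There are $s_\z$-regular measures $\mu_X^\z\leq e^{O(K)}\mu_X$ and $\mu_Y^\z\leq e^{O(K)}\mu_Y$, and a kernel $0\leq H(x,y)\leq F_\z(x+y)$ with $\|H\|^3\geq2^{q-2}$ with respect to these measures.
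\end{corollary}

These measures are standard. By \eqref{addchar}, so is the measure of any Bohr norm obtained from $\ell^{C}s^\flat$ by adding $O(pd+p^{10})$ characters with width at least $\rho_*$.

\section{Sifting, and an increment for one factor}\label{sift-sec}

We begin with a general form of the sifting argument of \cite{km}. Let $\mu',\mu''$ be $s'$-regular, let $U,F\geq0$, and put
\[ \Psi(y):=\E_{x\sim\mu'}U(x)F(x+y). \]
Let $m$ be an integer with $p\leq m=O(p^2)$. Take independent $\x\sim\mu'^{\otimes m}$, $y\sim\mu''$ and $v\sim\mu_{\ell^{10}s'}$, and set $F_\x(y):=\prod_iF(x_i+y)$ and $U_\x(v):=\prod_iU(x_i-v)$. By \eqref{inv} we have $\E_xU(x-v)F(x+y)\approx\Psi(y+v)$. Hence, for $\psi\geq0$,
\begin{equation}\label{sift-id}
\E_{\x,y,v}F_\x(y)U_\x(v)\psi(y+v)=(1+O(m/\ell))\,\E_y\Psi(y)^m\psi(y).
\end{equation}

\begin{proposition}[Sifting]\label{sift}
In this setting, suppose that $L:=(\E_y\Psi(y)^m)^{1/m}\geq1/2$, and that one of the following holds.
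\begin{enumerate}
\item[(a)] The three measures are standard, $m=O(p)$, $F\leq e^P\nu$, and $U\leq e^P\nu(\cdot+y')$ for some $y'$ with $s(y')\leq\ell^2$.
\item[(b)] We have $F\leq e^{O(K)}$, $\E_{\mu'}U=1$ and $U\leq e^{O(M)}$, where $K\leq M\lesssim p^{21}$.
\end{enumerate}
Then there are a tuple $\theta$ of $r$ characters and a probability measure $\pi\leq2e^k\mu''$ such that
\[ \E_{y\sim\pi}\Psi(y+t)\geq(1-O(\eps))L \qquad\text{whenever } s'[\theta](t)\leq\ell^{-30}. \]
In case \textup{(a)} we have $k=O(p^3)$ and $r=O(p^9)$. In case \textup{(b)} we have $k\lesssim p^{14}$ and $r\lesssim p^{51}$.
\end{proposition}

The point of case (a) is that $r$ does not depend on the sparsity of $\nu$. To achieve this we replace sparse weights by dense ones, one at a time, in the spirit of \cite{cfz}.

\begin{proof}
Let $\Pi:=\{\Psi\geq(1-\eps)L\}$. Let $\pi_1^\x$ and $\pi_2^\x$ be the probability measures proportional to $F_\x\mu''$ and $U_\x\mu_{\ell^{10}s'}$. Call $\x$ \emph{good} if $\pi_1^\x*\pi_2^\x(\Pi)\geq1-\eps$. Applying \eqref{sift-id} with $\psi=1$ and with $\psi=1_{G\setminus\Pi}$, we obtain
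\begin{equation}\label{goodx}
\E_\x1_{\x\text{ good}}(\E_yF_\x)(\E_vU_\x)\geq\big(\tfrac34-2\eps^{-1}(1-\eps)^m\big)L^m\geq\tfrac12L^m.
\end{equation}

In case (b) we have $\E_{\x,v}U_\x\leq2$ and $F_\x\leq e^{O(mK)}$. So some good $\x$ has $\E_yF_\x\geq L^m/16$ and $\E_vU_\x\geq e^{-O(mK)}$. For this $\x$ we have $\pi_1^\x\leq e^{O(mK)}\mu''$ and $\pi_2^\x\leq e^{O(mM)}\mu_{\ell^{10}s'}$. By Jensen's inequality,
\[ \E_y\,\pi_2^\x(\Pi-y)^k\geq e^{-O(mK)}(1-\eps)^k\geq(1-2\eps)^k \]
for a suitable $k=O(mK)$. Lemma \ref{ap} gives the result with $r=O(m^3K^2M)$.

In case (a), put $\nu_\x(y):=\prod_i\nu(x_i+y)$ and $\nu'_\x(v):=\prod_i\nu(x_i+y'-v)$. By Lemma \ref{remove}, both have mean at most $2$ for all but a tiny proportion of $\x$. So \eqref{goodx} provides $R=O(mP)$ and a set $\mathcal X$ of good tuples, of measure at least $e^{-R}$, on which
\[ \pi_1^\x\leq e^R\nu_\x\mu'', \qquad \pi_2^\x\leq e^R\nu_\x'\mu_{\ell^{10}s'}. \]
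We may assume that $R\geq1$. Let $k:=\lceil3R/\eps\rceil$ and $h_\x(v):=\pi_1^\x(\Pi-v)$. Jensen's inequality gives $\E_v\nu_\x'h_\x^k\geq e^{-R}(1-\eps)^k$ for $\x\in\mathcal X$.

Now $h_\x(v)^k$ is an average, over $y_1,\dots,y_k\sim\mu''$, of the functions $\prod_l1_\Pi(y_l+v)$. These functions do not depend on $\x$, and the coefficients are at most $e^{O(kK)}$. By Lemma \ref{remove}, $\E_\x1_{\mathcal X}|\E_v(\nu_\x'-1)h_\x^k|$ is therefore tiny. After discarding a tiny part of $\mathcal X$, we have $\E_vh_\x^k\geq\frac12e^{-R}(1-\eps)^k$ on $\mathcal X$. Thus the set $\{h_\x\geq1-2\eps\}$ has measure at least $e^{-O(R)}$. Let $\pi_3^\x$ be $\mu_{\ell^{10}s'}$ conditioned on this set.

We have $\pi_1^\x*\pi_3^\x(\Pi)\geq1-2\eps$. The same argument, with $y$ in place of $v$ and $\nu_\x$ in place of $\nu'_\x$, yields $\x\in\mathcal X$ with
\[ \E_y\,\pi_3^\x(\Pi-y)^k\geq\tfrac12e^{-R}(1-2\eps)^k\geq(1-3\eps)^k. \]
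Lemma \ref{ap} gives the result with $r=O(R^3)$.
\end{proof}

We return to Corollary \ref{manyz}. Put $\mu:=\mu_X*\mu_Y$. This measure is $s^\flat$-regular and does not depend on $\z$.

\begin{lemma}[An increment for the product]\label{product-inc}
For each $\z\in\mathcal Z$ there are a tuple $\theta^\circ$ of $O(p^9)$ characters and a probability measure $\pi\leq e^{O(K)}\mu$ such that $\E_{b\sim\pi}F_\z(b+t)\geq2^{q/5}$ whenever $s_\z[\theta^\circ](t)\leq\ell^{-30}$.
\end{lemma}

\begin{proof}
Take $x\sim\mu_X^\z$ and $y\sim\mu_Y^\z$, and let $m:=2\lceil50P/q\rceil=O(p)$. With $J$ as in \eqref{dual}, H\"older's inequality gives
\[ \|H\|^3=\E HJ\leq(\E H)^{1-1/m}\big(e^P\,\E\,\nu(x+y)J^m\big)^{1/m}. \]
The kernel $\nu(x+y)-1$ is bounded by $e^K$, and its $L^\infty\to L^1$ norm is tiny by Lemma \ref{remove}. By interpolation its $L^2\to L^2$ norm is tiny. Since $J^m=\langle\mathbf a_x^{\otimes m},\mathbf b_y^{\otimes m}\rangle$, with vectors of length $e^{O(K)}$, we may delete the factor $\nu(x+y)$ at the cost of a tiny error.

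Let $N_0$ be the largest of $1$ and the $L^m$ norms of the kernels $HH^*$ and $H^*H$. By Cauchy--Schwarz, $\E H\leq N_0^{1/2}$ and
\[ \E J^m\leq|\E_x\mathbf a_x^{\otimes m}|\,|\E_y\mathbf b_y^{\otimes m}|\leq N_0^m. \]
Thus $2^q\ll e^{q/100}N_0^{3/2}$, and $N_0\geq2^{3q/5}$. Interchanging $x$ and $y$ if necessary, we may assume that $N_0$ comes from $H^*H$. Since $F_\z^m\leq e^{O(K)}$, there is a set of $y'$ of measure at least $e^{-O(K)}$ for which $\Psi(y)=\E_xF_\z(x+y')F_\z(x+y)$ has $L^m$ norm at least $2^{q/2}$.

If $\E_xF_\z(x+y')\geq2^{q/4}$ for all these $y'$, take $\theta^\circ$ empty, and let $\pi$ be the law of $x+y'$ with $y'$ conditioned on this set. Otherwise fix a $y'$ for which this fails, and apply Proposition \ref{sift}(a) with $U=F_\z(\cdot+y')$. Note that $e^{-O(K)}\leq\E U<2^{q/4}$. We take $\pi$ to be the convolution of the resulting measure with $U\mu_X^\z/\E U$.
\end{proof}

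The frequencies $\theta^\circ$ need not correlate with $F_\z$, so we cannot yet say how they vary with $\z$. We now exchange them for frequencies which do correlate. Put
\[ \mu^\flat:=\mu_{\ell^{40}s^\flat}, \qquad \rho':=\rho\ell^{-100}, \qquad \kappa_b(v):=\big(\mu(b+v)/\mu(b)\big)^{1/2}. \]
By \eqref{inv}, $\kappa_b\approx1$ on the support of $\mu^\flat$.

\begin{lemma}[Choosing frequencies from the spectrum]\label{select}
For each $\z\in\mathcal Z$ there is a tuple $\theta$ of $O(p^9\log p)$ characters $\gamma$, each satisfying
\begin{equation}\label{spectrum}
\E_{b\sim\mu}\big|\E_{v\sim\mu^\flat}\kappa_b(v)F_\z(b+v)e(\gamma\cdot v)\big|^2\geq e^{-C_1K},
\end{equation}
with the following property. If $\mu_\z$ denotes the measure of the Bohr norm $(\ell^{50}s_\z)[\theta,\rho']$, then $F_\z*\mu_\z\geq2^{q/10}$ on a set of $\mu$-measure at least $e^{-O(K)}$.
\end{lemma}

\begin{proof}
Take $\theta^\circ$ and $\pi$ from Lemma \ref{product-inc}, and let $\pi_0$ be the measure of the Bohr norm $\ell^{40}(s_\z[\theta^\circ])$. By \eqref{addchar},
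\[ \pi_0\leq\ell^{O(p^9)}\mu_{\ell^{40}s_\z} \qquad\text{and}\qquad \pi_0\leq e^{O(K)}\mu^\flat. \]
Put $F_0:=F_\z\sqrt\mu$ and $\En(\gamma):=|\sum_bF_0(b)e(\gamma\cdot b)|^2/|G|$, so that $\sum_\gamma\En(\gamma)=\|F_0\|_2^2\leq e^{O(K)}$. By Plancherel's identity, the left-hand side of \eqref{spectrum} equals $\sum_{\gamma'}\En(\gamma')\widehat{\mu^\flat}(\gamma-\gamma')^2$.

Let $\Sigma$ be the set of $\gamma$ for which \eqref{spectrum} fails, and let $h(t):=\sum_{\gamma\in\Sigma}\En(\gamma)e(\gamma\cdot t)$. Then
\begin{equation}\label{bessel}
\sum_{\gamma\in\Sigma}\En(\gamma)\widehat\pi_0(\gamma)^2=\E_{t,t'\sim\pi_0}h(t-t')\leq e^{O(K)}\big(\E_{t,t'\sim\mu^\flat}|h(t-t')|^2\big)^{1/2}\leq e^{O(K)-C_1K/2},
\end{equation}
as one sees by expanding the square. Let $\Delta:=\{\gamma\notin\Sigma:\widehat\pi_0(\gamma)\geq1/2\}$. Lemma \ref{chang}, applied with the norm $\ell^{40}s_\z$, gives a tuple $\theta$ of $O(p^9\log p)$ elements of $\Delta$ such that $\widehat\mu_\z\geq1-\ell^{-7}$ on $\Delta$.

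We need accuracy $e^{-CK}$ rather than $\ell^{-7}$, and we cannot afford narrower windows. Instead we use a polynomial with small coefficients and a zero of high order at $1$; compare \cite{bek}, and the use of Bernstein's inequality in \cite{fei}. Let $k:=\lceil C_1K\rceil$ and
\[ \psi(X):=\binom{2k}k^{-1}\sum_{i=-k}^k(-1)^i\binom{2k}{k+i}X^{i^2}=1-\sum_{i=1}^ka_iX^{i^2}, \qquad |a_i|\leq2. \]
A difference of order $2k$ annihilates polynomials in $i$ of degree less than $2k$, so $\psi$ vanishes to order $k$ at $1$. By Taylor's theorem, $|\psi(X)|\leq(2k+1)(k^2(1-X))^k$ on $[0,1]$. Thus $|\psi(\widehat\mu_\z)|\leq2^{-k}$ on $\Delta$, while $|\psi(\widehat\mu_\z)|\leq2k+1$ everywhere.

Split $\Gd$ into $\Delta$, $\Sigma$ and the remaining characters, on which $\widehat\pi_0<1/2$. With powers of measures understood as convolutions, \eqref{bessel} gives
\[ \|F_0*\pi_0^{k}*\psi(\mu_\z)\|_2^2\leq e^{O(K)-C_1K/2}. \]
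Pair this function with $\pi/\sqrt\mu$, whose norm is at most $e^{O(K)}$. If $C_1$ is large, the result is at most $1$. On the other hand, \eqref{inv} gives
\[ \langle F_0*\pi_0^k*\mu_\z^{i^2},\pi/\sqrt\mu\rangle\approx\E_\pi F_\z*\pi_0^k*\mu_\z^{i^2} \qquad (0\leq i\leq k), \]
and for $i=0$ the right-hand side is at least $2^{q/5}$. So for some $i\geq1$ it is at least $2^{q/5}/5k$. Since $\pi*\pi_0^k*\mu_\z^{i^2-1}\leq e^{O(K)}\mu$ and $F_\z\leq e^{O(K)}$, the lemma follows.
\end{proof}

Put $c_0:=10^{-10}$ and $M:=C_2p^9K\log p$, where $C_2$ is large. Thus $M\lesssim p^{21}$.

\begin{corollary}[An increment for one factor]\label{one-factor}
There exist a Bohr norm $s_*$, obtained from $\ell^{50}s^\flat$ by adding at most $nd$ characters with width $\rho'$, a point $b_0$ with $s(b_0)\leq\ell^2$, a function $W:G\to[0,e^P]$, a set $E$ with $\mu_1(E)\geq e^{-M}$, a map $\theta:E\to\Gd^r$ with $r=O(p^9\log p)$, and functions $f_k,g_k$ bounded by $1$, such that the following holds. For every $h\in E$,
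\begin{equation}\label{correlate}
\prod_{k=1}^r\big|\E_{v\sim\mu^\flat}\,g_k(v)f_k(v+h)e(\theta_k(h)\cdot v)\big|\geq e^{-M},
\end{equation}
and, writing $\Xi_h:=(\xi_h,\theta(h))\in\Gd^{d+r}$,
\begin{equation}\label{gain}
\E_{t\sim\mu_{s_*}}\varphi_{\rho'}(\Xi_h\cdot t)\,\nu(b_0+t)\Big[W(t)\Big(\frac{1_A(b_0+t+h)}{\alpha'}-1-2c_0\Big)-c_0\Big]\geq e^{-O(K)}.
\end{equation}
\end{corollary}

\begin{proof}
By pigeonholing, we may assume that the tuples $\theta=\theta(\z)$ of Lemma \ref{select} all have the same length $r$. Take independent $\z\sim\mu_1^{\otimes n}$ and $b_0,\dots,b_r\sim\mu$. With probability at least $e^{-O((r+1)K)}$ we have $\z\in\mathcal Z$ and $F_\z*\mu_\z(b_0)\geq2^{q/10}$, and for each $k$ the inner average in \eqref{spectrum} has modulus at least $e^{-O(K)}$ at $(b,\gamma)=(b_k,\theta_k(\z))$. On this event put
\[ I_i:=\E_{t\sim\mu_\z}\nu(b_0+t)\prod_{l\leq i}\frac{1_A(b_0+t+z_l)}{\alpha'}. \]
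We have $I_0\approx1$ by \eqref{onevar}, and $I_n\geq2^{q/10}\geq2(1+4c_0)^n$. The first $i$ with $I_i\geq2(1+4c_0)^i$ therefore satisfies
\[ I_i-(1+2c_0)I_{i-1}-c_0I_0\geq c_0. \]
By averaging, we can fix $i$, the points $b_0,\dots,b_r$ and all $z_l$ with $l\neq i$, so that all of this holds for $h=z_i$ in a set $E$ with $\mu_1(E)\geq e^{-M}$.

Let $W$ be the product over $l<i$, and form $s_*$ from the $\xi_{z_l}$ with $l\neq i$. Then $\mu_\z$ is the measure of $s_*[\Xi_h,\rho']$, and \eqref{gain} follows from \eqref{addchar}. For \eqref{correlate}, take $f_k:=1_A(b_k+\cdot)$, and let $g_k$ be $\kappa_{b_k}$ times the remaining factors of $F_\z(b_k+\cdot)$, divided by $e^{O(K)}$.
\end{proof}

\section{Linearisation of the frequencies}\label{lin-sec}

We now show that $\theta(h)$ is, for many $h$, the derivative of a tuple of quadratic phases. The outline is that of \cite{gowers,gtu3}. Some care is needed because no loss exponential in the rank of the Bohr norm is acceptable. The notation of this section is local to it.

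\begin{proposition}[Linearisation]\label{linearise}
Let $\mu,\mu'$ be $s$-regular, and let $r+\log\ell\leq M\lesssim p^{21}$. Suppose that $\mu(E)\geq e^{-M}$, and that $\theta:E\to\Gd^r$ satisfies \eqref{correlate} for all $h\in E$, with $\mu'$ in place of $\mu^\flat$. Then there are
\begin{itemize}
\item a Bohr norm $s'\geq s$, with rank larger by $O(M^3)$ and depth larger by $O(p^{24})$,
\item a map $\eta':G\to\Gd^r$ which is $\iota_0$-symmetric for $s'$, and
\item a set $E'\subseteq E$ of measure at least $e^{-O(M)}$ under some $s'$-regular measure,
\end{itemize}
such that $|(\theta(h)-\theta(h')-2\eta'(h-h'))\cdot t|\leq\iota_0$ whenever $h,h'\in E'$ and $s'(h-h'),s'(t)\leq\ell^3$.
\end{proposition}

\begin{proof}
Call a probability or correlation \emph{large} if it is at least $e^{-O(M)}$. For $\xi,\xi'\in\Gd^r$, write $\xi\simeq\xi'$ if $|(\xi-\xi')\cdot t|\leq e^{O(M)}s(t)$ for all $t$. We shall only ever add or compose boundedly many such relations. Call $V\subseteq\Gd^r$ \emph{thin} if there is a list of $e^{O(M)}$ tuples such that each element of $V$ is $\simeq$ to one on the list. We use the following criterion.

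\smallskip
\noindent$(*)$ \emph{If there is a random tuple $\Theta$ such that $\P(\xi\simeq\Theta)$ is large for every $\xi\in V$, then $V$ is thin.}
\smallskip

\noindent To see this, take as the list a maximal subset of $V$ for which these events are disjoint. Put $s_1:=e^{CM}s$, $s_2:=\ell^{10}s_1$ and $s_3:=\ell^{10}s_2$. For $v\in G^r$ write $\langle\xi,v\rangle:=\sum_k\xi_k\cdot v_k$. Extend $\theta$ by zero outside $E$.

\emph{Step 1: additive quadruples.} Let $h\sim\mu$ and $v\sim\mu'^{\otimes r}$. By hypothesis there is a function $b$, supported on $E$ and bounded by $1$, such that
\[ \E_{h,v}\,b(h)e(\langle\theta(h),v\rangle)\prod_kg_k(v_k)f_k(v_k+h) \]
is large. By \eqref{tv} we may replace $h$ by $h+t$ and each $v_k$ by $v_k-t$, where $t\sim\mu_{s_1}$. For fixed $v$, the factors $g_k$ now depend only on $t$, and the factors $f_k$ only on $h$. Two applications of Cauchy--Schwarz remove them. We find that for a large proportion of $(h,h_0,t,t_0)$, the four points below lie in $E$ and
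\[ \xi:=\theta(h+t)-\theta(h+t_0)-\theta(h_0+t)+\theta(h_0+t_0) \]
has $|\E_ve(\langle\xi,v\rangle)|$ large. By \eqref{tv}, this implies that $\xi\simeq0$. Fix $h_0$ and $t_0$ so that this holds for a large set $\mathcal G$ of pairs $(h,t)$, and put $a(t):=\theta(h_0+t)$. Then
\begin{equation}\label{quad}
a(t)-a(t')\simeq\theta(h+t)-\theta(h+t') \qquad\text{whenever } (h,t),(h,t')\in\mathcal G.
\end{equation}

\emph{Step 2: differences.} Regard $\mathcal G$ as a bipartite graph, of density $\beta$ say. Call $(t,t')$ bad if its common neighbourhood has measure less than $\beta^2/20$. If $T_0$ is the neighbourhood of a random $h$, then the measure of $T_0\times T_0$, minus ten times that of its bad pairs, has mean at least $\beta^2/2$. So there is a large $T_0$ in which at most a tenth of the pairs are bad. Let $T$ consist of those $t\in T_0$ which form a bad pair with at most a fifth of $T_0$. This is at least half of $T_0$. For all $t_1,t_2\in T$, there is a large proportion of triples $(h_1,t,h_2)$ such that $t_1,h_1,t,h_2,t_2$ is a path in $\mathcal G$.

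Choose $t_3$ so that $T$ is large for the translate $\mu_T$ of $\mu_{s_2}$ centred at $t_3$, and restrict $T$ to the support of $\mu_T$. Given a path, put $(H_1,H_2,u):=(h_1+t_1,h_2+t_2,t-t_1)$. By \eqref{quad},
\[ a(t_1)-a(t_2)\simeq\theta(H_1)-\theta(H_1+u)+\theta(H_2+u+t_1-t_2)-\theta(H_2). \]
By \eqref{inv}, the law of $(H_1,H_2,u)$ is $\approx$ that of $(h_1,h_2,t-t_3)$, whatever $t_1,t_2\in T$ may be. So $(*)$ shows that for each $x$ the set
\[ V_x:=\{a(t_1)-a(t_2):t_1,t_2\in T,\ t_1-t_2=x\} \]
is thin.

\emph{Step 3: longer sums.} Let $t\sim\mu_T$ and $x,x'\sim\mu_{s_3}$. By Cauchy--Schwarz, $\P(t+x,t+x'\in T)$ is large. Fixing $x'$, we get a translate $\mu_D$ of $\mu_{s_3}$ such that $\P(t,t+x\in T)$ is large when $x\sim\mu_D$. For each $x$, sort the $t$ with $t,t+x\in T$ into $e^{O(M)}$ classes, according to the member of the list for $V_x$ that represents $a(t+x)-a(t)$. Classes of measure less than $e^{-CM}$ account for at most half of the probability. So there are $t_4\in T$ and a set $D$, large for $\mu_D$, with the following property. For each $x\in D$ we have $t_4+x\in T$, and there is a large set of $t$ with $t,t+x\in T$ and
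\[ \psi(x):=a(t_4+x)-a(t_4)\simeq a(t+x)-a(t). \]

We claim that
\[ V:=\Big\{\sum_{i=1}^{12}(-1)^i\psi(x_i):x_i\in D,\ \sum_{i=1}^{12}(-1)^ix_i=0\Big\} \]
is thin. The argument is a cyclic rearrangement of the kind used in \cite{tao}. Put $x_i':=(-1)^ix_i$, take independent $u_1,\dots,u_{12}\sim\mu_T$, and let $y_i:=u_i+x_1'+\dots+x_{i-1}'$. With large probability, every $i$ satisfies $y_i,y_i+x_i'\in T$ and $(-1)^i\psi(x_i)\simeq a(y_i+x_i')-a(y_i)$. In that case, with indices modulo $12$,
\[ \sum_i(-1)^i\psi(x_i)\simeq\sum_i\big(a(y_i+x_i')-a(y_{i+1})\big)\in\sum_iV_{u_i-u_{i+1}}. \]
The claim follows from $(*)$, on taking $\Theta$ to be a sum of uniformly random members of the lists for the sets $V_{u_i-u_{i+1}}$.

\emph{Step 4: an approximate homomorphism.} Let $v\in G^r$ have independent coordinates with law $\mu_{e^{CM}s}$. If $C$ is large, then $\langle\xi-\xi',v\rangle$ is within $1/100$ of an integer whenever $\xi\in V$ and $\xi'$ is its representative on the list. If $|\E_ve(\langle\xi',v\rangle)|\geq1/2$, then $\xi'\simeq0$ by \eqref{tv}. For any other $\xi'$ on the list, the probability that $\langle\xi',v\rangle$ is within $1/20$ of an integer is at most $4/5$. So we can choose $O(M)$ samples $v$ such that each of these other $\xi'$ fails this for some sample.

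Pass to a large subset $D'\subseteq D$ on which $\langle\psi(x),v\rangle$ lies in a fixed arc of length $1/1000$ for each sample. Every element of $V$ formed from points of $D'$ is then $\simeq0$.

By Corollary \ref{bog}(i), $2D'-2D'$ contains $\{s_4\leq1\}$, where $s_4=\ell^{30}(s_3[\theta'])$ for a tuple $\theta'$ of $O(M^3)$ characters. For each $x$ in this set, choose one representation $x=x_1+x_2-x_3-x_4$ and put $\eta_1(x):=\psi(x_1)+\psi(x_2)-\psi(x_3)-\psi(x_4)$. Set $\eta_1:=0$ elsewhere, and let $E':=h_0+t_4+D'\subseteq E$. As long as the arguments of $\eta_1$ lie in $\{s_4\leq1\}$, we have
\begin{equation}\label{hom}
\eta_1(x+x')\simeq\eta_1(x)+\eta_1(x'), \qquad \theta(h)-\theta(h')\simeq\eta_1(h-h')\quad(h,h'\in E').
\end{equation}

\emph{Step 5: symmetry.} Put $s_5:=\iota_0^{-3}s_4$ and $s_6:=e^{CM}s_5$. When paired with an element of $\{s_5\leq\ell^3\}$, the errors in \eqref{hom} are at most $\iota_0^2$. Fix $k\leq r$, and let $\beta_k(x,y)$ be the $k$th coordinate of $\eta_1(x)\cdot y$.

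Choose $h_3$ so that $\mu_{s_6}(E'-h_3)$ is large. In the $k$th factor of \eqref{correlate}, put $h=h_3+x$ and $v=v_0+y$, with $x\sim\mu_{s_6}$ and $y\sim\mu_{s_5}$, and fix $v_0$ by averaging. By \eqref{hom}, $\theta_k(h)\cdot y-\beta_k(x,y)$ is independent of $h\in E'$, up to $O(\iota_0^2)$. Hence
\[ \big|\E_{x,y}\,b_1(x)b_2(y)b_3(x+y)e(\beta_k(x,y))\big| \]
is large, for some functions $b_i$ bounded by $1$. Apply Cauchy--Schwarz to remove $b_2$, which duplicates $x$. Then substitute $y=u-x-x'$, using \eqref{tv}, and fix $u$. We find that
\[ \big|\E_{x,x'}\,b_4(x)b_5(x')e(\beta_k(x',x)-\beta_k(x,x'))\big| \]
is large. Apply Lemma \ref{bias} to this antisymmetric form, with the norms $s_5\leq s_6$. Doing so for every $k$, we obtain a tuple $\theta''$ of $O(rM)$ characters such that $\eta_1$ is $\frac12\iota_0$-symmetric for $s_7:=\iota_0^{-2}(s_6[\theta''])$.

Finally, put $\eta'(x):=\eta_1(x/2)$ and $s':=2s_7(\cdot/2)$. Since $\eta'(x)\cdot y=2\eta_1(x/2)\cdot(y/2)$, the map $\eta'$ is $\iota_0$-symmetric for $s'$. The remaining claim follows from \eqref{hom}.
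\end{proof}

\section{The increment on a quadratic cell}\label{inc-sec}

We now complete the proof of Proposition \ref{increment}. Apply Proposition \ref{linearise} to the data of Corollary \ref{one-factor}, with the norm $s_*$, obtaining $s'$, $\eta'$ and $E'$. Put
\[ \tilde\eta:=(\eta/12,\eta'):G\to\Gd^{d+r}, \]
with associated forms $\tilde Q$ and $\tilde B$. We have $s'\geq\ell^{100}s(\cdot/72)$, and $(\eta(x)/12)\cdot y=12\eta(x/12)\cdot(y/12)+O(\iota)$ on $\{s'\leq\ell^3\}$. Thus $\tilde\eta$ is $O(\iota)$-symmetric for $s'$. Moreover
\begin{equation}\label{derivative}
(\Xi_h-\Xi_{h'})\cdot t=\tilde B(h-h',t)+O(\iota)
\end{equation}
whenever $h,h'\in E'$ and $s'(h-h'),s'(t)\leq\ell^3$.

By Proposition \ref{regularise}, there is $s''\geq\ell^{10}s'$ for which $\bar\eta:=(\tilde\eta,\eta)$ is equidistributed. Its form is $\bar Q=(\tilde Q,Q)$. Considering only those $\lambda$ which are supported on the first $d+r$ coordinates, we see that $\tilde\eta$ is equidistributed too. In this section, ``standard'' refers to $s''$. Let $\tilde\nu$ and $\bar\nu$ be the normalised windows of width $\rho^+:=\rho'\ell^{-10}$ for these two maps.

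\emph{Separating the variables.} Put
\[ \Phi(h,t):=W(t)\Big(\frac{1_A(b_0+t+h)}{\alpha'}-1-c_0\Big)-\frac{c_0}2. \]
Multiply \eqref{gain} by $1_{E'}(h)$, and average over the measure for which $E'$ is large. The result is at least $e^{-O(M)}$. Replacing the square bracket by $\Phi$ reduces its negative terms by a fixed proportion. After this replacement, the lower bound therefore survives any change of the non-negative weight by a factor $\approx1$.

By \eqref{inv}, we may then write $h=h_0+x$ and $t=t_0+y$ with $x,y\sim\mu_{s''}$. For fixed $h_0$ and $t_0$, and for $h\in E'$, \eqref{derivative} gives
\[ \Xi_h\cdot t=u(x)+\xi\cdot y+\tilde Q(x+y)-\tilde Q(y) \]
for some function $u$ and some $\xi\in\Gd^{d+r}$. Similarly, $\nu(b_0+t)$ is a window in $Q(y)+\xi'\cdot y$, where $\xi':=2\eta(b_0+t_0)$. Now insert the partitions of unity
\begin{gather*}
1\approx\E_{y_1\sim\mu_{s''}}\tilde\nu\big(\tilde Q(x+y)-\tilde Q(y_1)\big), \qquad 1\approx\E_{y_2\sim\mu_{s''}}\bar\nu\big(\bar Q(y)-\bar Q(y_2)\big),\\
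1=\widehat\varphi_{\rho^+}(0)^{-1}\int_{\T^{2d+r}}\varphi_{\rho^+}\big((\xi,\xi')\cdot y-u_0\big)\,du_0,
\end{gather*}
the first two of which come from \eqref{onevar}. On the support of these three narrow windows, the weight $1_{E'}(h)\varphi_{\rho'}(\Xi_h\cdot t)\nu(b_0+t)$ is independent of $y$ up to a factor $\approx1$.

Fix $h_0,t_0,y_1,y_2,u_0$ by averaging, and write
\[ N_1(b):=\tilde\nu\big(\tilde Q(b)-\tilde Q(y_1)\big), \qquad N_2(y):=\bar\nu\big(\bar Q(y)-\bar Q(y_2)\big). \]
Let $\mu''$ be the probability measure proportional to $\mu_{s''}(y)\varphi_{\rho^+}((\xi,\xi')\cdot y-u_0)$. We obtain a function $U\geq0$ with $\E_{\mu_{s''}}U=1$ and
\begin{equation}\label{separated}
\E_{x\sim\mu_{s''},\,y\sim\mu''}\,U(x)N_2(y)N_1(x+y)\Phi(h_0+x,t_0+y)>0.
\end{equation}
Before normalisation this average was at least $e^{-O(M)}$, and all of its factors were at most $e^{O(K)}$. Hence $U\leq e^{O(M)}$ and $\mu''\leq e^{O(M)}\mu_{s''}$. In particular, $\mu''$ is standard, and it is regular for $s''':=s''[(\xi,\xi'),\rho^+]$.

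\emph{A large convolution.} Put $b_1:=b_0+t_0+h_0$, and define
\begin{gather*}
F(b):=\frac{N_1(b)1_A(b_1+b)}{(1+c_0)\alpha'},\\
\Psi(y):=\E_xU(x)F(x+y), \qquad \Psi_0(y):=\E_xU(x)N_1(x+y).
\end{gather*}
By Lemma \ref{remove}, $\E_y|\Psi_0-1|$ is tiny. By \eqref{onevar}, $\E_yN_2\approx1$. Inequality \eqref{separated} says that
\[ \E_y\,N_2(y)\Big((1+c_0)W(t_0+y)\big(\Psi(y)-\Psi_0(y)\big)-\tfrac12c_0\Psi_0(y)\Big)>0. \]
Since $0\leq W\leq e^P$, it follows that for any $m\geq1$,
\[ \E_yN_2\Psi^m\geq\E_yN_2\max(\Psi-1,0)\gg e^{-P}. \]
Take $m:=\lceil2P/\eps\rceil$, and use \eqref{sift-id} with the norm $s'''$, once with $\psi=N_2$ and once with $\psi=1$. For fixed $\x$, Lemma \ref{remove} removes the factor $N_2(y+v)$ from the left-hand side. The error is tiny, because $F_\x$ and $U_\x$ are at most $e^{O(mM)}$ and $mM\lesssim p^{23}$. Thus $\E_y\Psi^m\gg e^{-P}$, and so $(\E_y\Psi^m)^{1/m}\geq1-\eps$.

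\emph{The new cell.} Apply Proposition \ref{sift}(b). It gives a tuple $\theta^+$ of $\lesssim p^{51}$ characters and a measure $\pi$ such that, with $s^+:=\ell^{40}(s'''[\theta^+])$,
\[ \E_{y\sim\pi,\,t\sim\mu_{s^+}}\Psi(y+t)\geq1-O(\eps). \]
The law of $y+t$ is at most $\exp(p^{15})\mu''$, so the corresponding average of $\Psi_0$ is $\approx1$. Subtracting and fixing $b=x+y$, we get
\[ \E_{t\sim\mu_{s^+}}N_1(b+t)\Big(\frac{1_A(b_1+b+t)}{(1+c_0)\alpha'}-(1-O(\eps))\Big)\geq\eps. \]
Here $N_1(b+t)$ is a multiple, by a factor at most $e^K$, of a weight $\varphi_{\rho^+}(\tilde Q(t)+2\tilde\eta(b)\cdot t+u)$ with $u$ constant. If $\eps$ is small enough in terms of $c_0$, then $(1-O(\eps))(1+c_0)\alpha'\geq(1+\eps)\alpha$. So $A$ has density $(1+\eps)\alpha$ on a cell of type $(s^+,d+r,\rho\ell^{-110},C\iota)$.

It remains to add up the costs. Linearisation raised the rank by $O(M^3)\lesssim p^{63}$, and all other steps together raised it by $\lesssim p^{51}$. The two regularisations raised the depth by $\lesssim p^{34.5}$, and all other steps together raised it by $O(p^{24})$. Finally, $r=O(p^9\log p)$. This proves Proposition \ref{increment}, and with it Theorems \ref{count} and \ref{main}. \qed

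\appendix
\section{Local almost-periodicity}\label{app}

Here we prove the linear results used above. In each of them the number of new characters is independent of the rank of $s$. The first is a form of Sanders's local version \cite{sanders-sumsets} of Chang's lemma \cite{chang}. We need the generators to come from a prescribed set.

\begin{lemma}[Local Chang lemma]\label{chang}
Let $\pi\leq e^M\mu_s$ be a probability measure, where $1\leq M\leq\ell$, and let $\Delta\subseteq\{\gamma:|\widehat\pi(\gamma)|\geq1/2\}$. Then there is a tuple $\theta$ of at most $32M$ elements of $\Delta$ such that $|\gamma\cdot t|\leq\ell^2s[\theta](t)$ for all $\gamma\in\Delta$ and $t\in G$.
\end{lemma}

\begin{proof}
For $\theta\in\Delta^r$ and $a\in\C^r$ with $|a_i|\leq1/8$, put $g_a(x):=\Re\sum_ia_ie(\theta_i\cdot x)$, and let $Z(\theta):=\max_a\E_{\mu_s}e^{g_a}$. Jensen's inequality for $\pi$ gives $Z(\theta)\geq e^{-M+r/16}$. Choose $\theta$ of maximal length subject to $Z(\theta)\leq e^{r/32}$. Then $r\leq32M$.

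Let $\gamma\in\Delta$. By maximality, there are $a$ and $|a'|\leq1/8$ such that the probability measure $\mu'$ proportional to $e^{g_a}\mu_s$ satisfies
\[ e^{1/32}<\E_{x\sim\mu'}\exp\big(\Re\,a'e(\gamma\cdot x)\big)\leq1+\tfrac18|\widehat{\mu'}(\gamma)|+\tfrac1{64}. \]
Hence $|\widehat{\mu'}(\gamma)|\geq1/8$. Since $|g_a|\leq4M$, we have $\E_{\mu'}s\ll\ell$. Also $|g_a(x+t)-g_a(x)|\leq\sqrt r\,|\theta\cdot t|$. As in \eqref{tv}, it follows that $|\gamma\cdot t|\leq8\|\mu'(\cdot+t)-\mu'\|_1\ll\ell s[\theta](t)$.
\end{proof}

The next proof localises the exponential form of Croot--Sisask sampling \cite{cs} found by Hosseini, Kelley and Lovett \cite{hkl}. Fei \cite{fei} independently obtained the same cubic bound by another method.

\begin{lemma}[Almost-periodicity]\label{ap}
Let $\mu$ be $s$-regular, let $\pi_2\leq e^R\mu_{\ell^{10}s}$ be a probability measure, and let $\Pi\subseteq G$. Suppose that $k,R\geq1$, that $k^2R\leq p^{64}$, and that $g(y):=\pi_2(\Pi-y)$ satisfies $\E_\mu g^k\geq(1-3\eps)^k$. Then there are a tuple $\theta$ of $O(k^2R)$ characters and a probability measure $\pi\leq2e^k\mu$ such that $\pi(\Pi-t)\geq1-O(\eps)$ whenever $s[\theta](t)\leq\ell^{-30}$.
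\end{lemma}

\begin{proof}
Let $Z:=\E_\mu e^{kg}$ and $\pi_1:=e^{kg}\mu/Z$, so that $\pi_1\leq e^k\mu$. Since $e^{g-1}\geq g$, we have $Z\geq e^k(1-3\eps)^k$. Relative entropy is non-negative, so $\E_{\pi_1}g\geq k^{-1}\log Z\geq1-O(\eps)$. We shall take $\pi:=\pi_1*\pi_2$. It then suffices to show that $\|\pi_1(\cdot+t)-\pi_1\|_1=O(\eps)$. By Cauchy--Schwarz, this follows from $\|f(\cdot+t)-f\|_2=O(\eps)$, where $f:=\sqrt{\pi_1}$.

Let $J:=\lceil k^2/\eps^2\rceil$. For $a\in G^J$ put $g_a(y):=J^{-1}\sum_i1_\Pi(y+a_i)$ and $f_a:=(e^{kg_a}\mu/Z)^{1/2}$. If $a\sim\pi_2^{\otimes J}$, then Hoeffding's lemma and Jensen's inequality give
\[ \E_a\big(e^{k(g_a(y)-g(y))/2}-1\big)^2\leq e^{k^2/8J}-1\leq\eps^2/2 \]
for every $y$. So $\|f_a-f\|_2\leq\eps$ with probability at least $1/2$. Call such $a$ good.

The good tuples have measure $\gg e^{-RJ}$ under $\mu_{\ell^{10}s}^{\otimes J}$. By \eqref{inv} and averaging, there are $a$ and a set $X$ with $\mu_{\ell^{20}s}(X)\gg e^{-RJ}$ such that $a+(t,\dots,t)$ is good for all $t\in X$. For $t,t'\in X$ we have $f_{a+t}(y+t'-t)\approx f_{a+t'}(y)$, and hence $\|f(\cdot+t'-t)-f\|_2\leq3\eps$.

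Let $\pi_X$ be $\mu_{\ell^{20}s}$ conditioned on $X$. Squaring the last bound and averaging over $t,t'\sim\pi_X$, we see that the characters with $|\widehat\pi_X|<1/2$ carry only $O(\eps^2)$ of the $L^2$ mass of $f$. By Lemma \ref{chang}, there is a tuple $\theta$ of $O(RJ)$ characters such that all other characters $\gamma$ satisfy $|\gamma\cdot t|\leq\ell^{22}s[\theta](t)$. Plancherel's identity completes the proof.
\end{proof}

Finally, we deduce two forms of Bogolyubov's lemma. The route from almost-periodicity to the first is that of Sanders \cite{sanders-br}.

\begin{corollary}[Local Bogolyubov lemmas]\label{bog}
Let $\mu$ be $s$-regular and let $\mu(E)\geq e^{-M}$, where $M\geq\log\ell$.
\begin{enumerate}
\item[(i)] If $M\lesssim p^{21}$, then $2E-2E\supseteq\{s[\theta]\leq\ell^{-30}\}$ for a tuple $\theta$ of $O(M^3)$ characters.
\item[(ii)] If $M\leq p^{25}$, then $kE-kE\supseteq\{s[\theta]\leq e^{-CM}\}$ for some $k=O(M)$ and a tuple $\theta$ of $O(M)$ characters.
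\end{enumerate}
\end{corollary}

\begin{proof}
By \eqref{inv}, there is $x$ with $\mu_{\ell^{10}s}(E-x)\geq e^{-M}/2$. Let $\pi_2$ be $\mu_{\ell^{10}s}$ conditioned on $E-x$.

For (i), apply Lemma \ref{ap} with $\Pi:=E+E-x$ and $k:=\lceil M/\eps\rceil$, noting that $g=1$ on $E$. For the stated $t$, both $\Pi$ and $\Pi-t$ have $\pi$-measure greater than $1/2$, so they intersect.

For (ii), let $f$ be the convolution of $1_E\sqrt\mu$ with $k-1$ copies of $\pi_2$, where $k:=\lceil10M\rceil$. Then $\langle f,\sqrt\mu\rangle\approx\mu(E)$, so $\|f\|_2\geq e^{-M}/2$. Lemma \ref{chang} and Plancherel's identity give a tuple $\theta$ of $O(M)$ characters with
\[ \|f(\cdot+t)-f\|_2\leq2^{2-k}+\ell^{12}s[\theta](t). \]
For the stated $t$ this is less than $\|f\|_2$. So the supports of $f$ and $f(\cdot+t)$ meet, and $t\in kE-kE$.
\end{proof}

\end{document}
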